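\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=0.8in,bottom=0.8in,left=1.25in,right=1.25in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\bbP}{\mathbb P}\newcommand{\bbT}{\mathbb T}\newcommand{\bbB}{\mathbb B}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}\newcommand{\cK}{\mathcal K}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\cR}{\mathcal R}\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}
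\newcommand{\bF}{\mathbf F}\newcommand{\bI}{\mathbf I}
\newcommand{\sR}{\mathsf R}\newcommand{\sB}{\mathsf B}\newcommand{\sF}{\mathsf F}
\newcommand{\fC}{\mathfrak C}\newcommand{\fE}{\mathfrak E}
\newcommand{\Mbar}{\overline M}
\newcommand{\vir}{\mathrm{vir}}\newcommand{\BM}{\mathrm{BM}}
\newcommand{\RcHom}{R\mathcal Hom}
\DeclareMathOperator{\RHom}{RHom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\cyc}{cyc}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}\DeclareMathOperator{\Supp}{Supp}

\title[Stable pairs on log CY 4-folds]{Stable pairs on log Calabi-Yau 4-folds and \\ a GW/DT correspondence for Fano 4-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y$ be a smooth projective 4-fold with a smooth anti-canonical divisor $D$. We construct a canonically oriented, deformation invariant virtual class for stable pairs on $Y$ relative to $D$, with no assumption on the Hilbert schemes of $D$. When $Y$ is Fano, we prove a Gromov-Witten/Donaldson-Thomas correspondence in genus zero and one. In particular, stable pairs compute the quantum cohomology of $Y$.
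\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background/Motivation}
The virtual classes of Borisov-Joyce and Oh-Thomas \cite{BJ,OT1} count sheaves on 4-folds with trivial canonical bundle. On such 4-folds, Cao, Maulik and Toda \cite{CMT} conjectured that stable pairs recover the genus zero and genus one curve counts of \cite{KP}. Karpov and Thimm \cite{KT} have recently proved this by extending the method of Pardon \cite{Par}. To our knowledge there is no such theorem for Fano 4-folds. Even on $\bbP^4$, the sheaf counting side has been missing.

Cao, Zhao and Zhou \cite{CZZ} began the Donaldson-Thomas theory of a 4-fold $Y$ relative to a smooth anti-canonical divisor $D$, with GW/DT correspondences as a goal. They show that restriction to $D$ is a $(-1)$-shifted Lagrangian. To extract invariants, they assume that the Hilbert scheme of $D$ is a global derived critical locus. To orient the theory, they take $Y$ to be the total space of a line bundle on a 3-fold. In this paper we count curves without either hypothesis, and compare the result with Gromov-Witten theory when $Y$ is Fano.

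\subsection{Flagged pairs and relative invariants}
Let $P_n(Y/D,\beta)$ be the Li-Wu stack \cite{LW} of relative stable pairs $\cO\to F$ of class $\beta$ with $\chi(F)=n$. The restriction of $F$ to the boundary has length
$$d:=D\cdot\beta .$$
We add a complete flag of subsheaves of this restriction, and call the resulting stack $M_n(Y/D,\beta)$. The boundary data are now $d$ points of $D$, and these move in a smooth space.

\begin{theorem}[Theorems \ref{thm obs}, \ref{thm ori}, Propositions \ref{prop iso}, \ref{prop smooth}]\label{intro A}
Let $Y$ be a smooth projective 4-fold, $D\in|-K_Y|$ a smooth divisor, and $d\geq0$. Then $M_n(Y/D,\beta)$ has an isotropic symmetric obstruction theory over the stack of expansions, with a canonical orientation. Pushing forward its virtual class and dividing by $d!$ gives a deformation invariant class
$$[P_n(Y/D,\beta)]^{\vir}\in H_{2(n+d)}(P_n(Y/D,\beta),\Q).$$
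On the open locus of smooth connected curves of genus $g=1-n$ transverse to $D$, it is the usual virtual class of embedded curves, multiplied by a sign $\epsilon_{g,d}$ which depends only on $g$ and $d$.
\end{theorem}

\subsection{GW/DT correspondence}
Let $Z_\beta$ be the Chow variety of effective 1-cycles of class $\beta$, and write $\cyc$ for the maps to $Z_\beta$ from moduli of pairs or of stable maps. Addition of cycles makes $\bigoplus_\beta H_*(Z_\beta,\Q)$ a ring. Define the \emph{connected classes} $\sF_{n,\beta}\in H_{2(n+d)}(Z_\beta,\Q)$ by
\begin{equation}\label{eq log}
\sum_{n,\,\beta>0}\sF_{n,\beta}\,q^nQ^\beta=\log\Big(1+\sum_{n,\,\beta>0}\cyc_*[P_n(Y/D,\beta)]^{\vir}\,q^nQ^\beta\Big).
\end{equation}
On $\Mbar_{0,1}(Y,\beta)$, let $\psi$ be the cotangent line class and put
$$\Theta:=\ev^*c_2(Y)+\psi\,\ev^*c_1(Y)+2\psi^2 .$$

\begin{theorem}[Theorem \ref{thm main}]\label{intro B}
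Let $Y$ be a Fano 4-fold with a smooth anti-canonical divisor $D$, and let $\beta>0$.
\begin{enumerate}
\item $\sF_{n,\beta}=0$ for $n\geq2$.
\item $\sF_{1,\beta}=\epsilon_{0,d}\,\cyc_*[\Mbar_{0,0}(Y,\beta)]^{\vir}$.
\item Unless $\beta$ is twice the class of a curve of anti-canonical degree one,
$$\sF_{0,\beta}=\epsilon_{1,d}\,\cyc_*\Big([\Mbar_{1,0}(Y,\beta)]^{\vir}+\frac1{24}\,\Theta\cap[\Mbar_{0,1}(Y,\beta)]^{\vir}\Big).$$
\end{enumerate}
\end{theorem}

Integrating $\gamma\in H^*(Y)$ over the universal cycle gives the primary insertion $\hat\gamma\in H^{*-2}(Z_\beta)$. It is additive in the cycle, so pairing with such insertions turns \eqref{eq log} into the logarithm of the numerical generating series.

\begin{corollary}
For all $\gamma_1,\dots,\gamma_k\in H^*(Y,\Q)$,
$$\int_{\sF_{1,\beta}}\hat\gamma_1\cdots\hat\gamma_k=\epsilon_{0,d}\,\langle\gamma_1,\dots,\gamma_k\rangle^Y_{0,\beta}.$$
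Hence the stable pair invariants of $(Y,D)$ determine the big quantum cohomology of $Y$.
\end{corollary}

For example, stable pairs on $\bbP^4$ relative to a smooth quintic count the rational curves of each degree which meet general linear subspaces.

To prove Theorem \ref{intro B}, we first show that the logarithm is supported on connected cycles. We then deform neighbourhoods of all cycles at once, in a single complex analytic family with smooth base. After this deformation, both sides of (2) count embedded rational curves, and both sides of (3) count embedded elliptic curves. For this reason we work throughout with analytic families of non-compact 4-folds.

\subsection{Related works and some future directions}
Deforming neighbourhoods of cycles by regluing is due to Pardon \cite{Par}. Its use on Calabi-Yau 4-folds, with the passage to connected cycles, is due to Karpov-Thimm \cite{KT}. They rely on orientations and analytic virtual classes constructed by Karpov \cite{Kar1,Kar2}, following \cite{JU,BJ}. Those results concern smooth Calabi-Yau fibres, whereas our fibres have boundary and normal crossing singularities, so we give different constructions. Liu \cite{Liu} has extended \cite{CZZ} to a logarithmic theory, whose curve counting part rests on shifted Lagrangian classes.

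Several further ideas are borrowed. Flags are suggested by the Hall product of $d$ points \cite{KS} and the corresponding Lagrangian correspondences \cite{BD}. The definition in \S\ref{sec vir} is a sheaf theoretic form of the real projection of the cone in \cite{BJ,OT2}; compare \cite{Kin}. Deducing isotropy from the vanishing of a Chern character follows \cite{Pri,Park,CZZ}. The gluing in \S\ref{sec conn} is modelled on \cite{Li}, and Lemma \ref{lem genus one} is a version of the calculations in \cite{Zin,KP}.

We do not evaluate the universal signs $\epsilon_{g,d}$. Nor do we prove a comparison for $n<0$. The classes $\sF_{1-g,\beta}$ can be nonzero for $g$ up to $d+1$, and it would be interesting to relate them to higher genus Gromov-Witten theory.

\section{Recollection of relative stable pairs}

Homology has rational coefficients, and spaces and stacks are complex analytic. For projective $Y$, our moduli stacks are the analytifications of the algebraic ones.

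\begin{definition}
A \emph{log CY family} is a holomorphic submersion $Y\to B$ of complex manifolds with 4-dimensional fibres, a divisor $D\subset Y$ smooth over $B$, and a trivialization $\Omega$ of $\omega_{Y/B}(D)$. The fibres need not be compact or connected.
\end{definition}

Let $\cA$ be the stack of expansions, which is smooth of dimension zero, and let $(\cY,\cD)\to B\times\cA$ be the universal expansion. All components of $D$ are expanded simultaneously. We have $\cD=D\times\cA$, and $\Omega$ trivializes $\omega_\cY(\cD)$ by the blow-up calculation in \cite[\S2.1]{CZZ}. Canonical bundles are always relative to the base.

A \emph{relative stable pair} is a map $\cO\to F$ on a fibre of $\cY$ such that:
\begin{itemize}
\item $F$ is pure of dimension one, has compact support, and is normal to $\cD$ and to the singular divisors;
\item the cokernel has finite support, disjoint from these divisors;
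\item only finitely many rescalings of the bubbles preserve the pair.
\end{itemize}
Near any point of the support we can write
\begin{equation}\label{eq chart}
\cY=\cN\times\bbB ,
\end{equation}
where $\bbB\subset\C^3$ is a ball and $\cN$ is a family of smooth or nodal curve germs. The divisors are pulled back from $\cN$, and $F$ is finite and flat over $\cN$. In particular $F$ locally has a Koszul resolution of length three.

Let $P_n=P_n(Y/D)$ be the stack of such pairs with $\chi(F)=n$. Let $Z(Y/B)$ be the Barlet space of compact 1-cycles in the fibres \cite{Bar}. Contracting the bubbles defines $\cyc:P_n\to Z(Y/B)$. The length $d$ of $F|_\cD$ is the intersection number of this cycle with $D$.

\begin{lemma}\label{lem proper}
$P_n$ is a Deligne-Mumford stack and $\cyc$ is proper.
\end{lemma}

\begin{proof}
On a neighbourhood of $\Supp F$, choose a divisor made of small hypersurfaces transverse to the components. A high twist of $F$ is globally generated and has no $H^1$. So the sheaves near $F$ have a smooth atlas which is open in a relative Douady space \cite{Pou}, and their sections form a linear space over it. The remaining conditions are open, and stabilizers are finite.

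For properness, work over a small open set $Z_0\subset Z(Y/B)$. Let $\Sigma$ be a high order infinitesimal neighbourhood of the support of the universal cycle. The multiplicities of a pair are bounded in terms of its cycle, so by purity every pair over $Z_0$ lives on the preimage of $\Sigma$ in $\cY$.

The map $\Sigma\to Z_0$ is proper with one dimensional fibres, so we may assume it is projective. Write $\cO_\Sigma(D)$ as a difference of very ample bundles. This embeds $\Sigma$ in $\bbP\times Z_0$, where $\bbP$ is the projective completion of $\cO(1,-1)$ over a product of two projective spaces, and $D$ is cut out by the zero section. Expansions are compatible with this embedding. Thus $P_n|_{Z_0}$ is topologically a closed substack of the product of $Z_0$ with a Li-Wu stack of $\bbP$, and the latter is proper \cite{LW}.
\end{proof}

The stacks $\Mbar_{g,k}(Y/B)$ of connected stable maps are also proper over $Z(Y/B)$, away from the zero cycle. They have virtual classes in Borel-Moore homology, compatible with base change \cite{Par}.

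\section{Symmetric obstruction theories}

\begin{definition}
A \emph{flagged pair} is a relative stable pair with subsheaves
$$0=G_0\subset G_1\subset\dots\subset G_d=F|_\cD$$
such that $G_j/G_{j-1}$ has length one. We denote its support by $p_j\in D$. The stack $M_n=M_n(Y/D)$ of flagged pairs is projective over $P_n$.
\end{definition}

Let $\varrho:\cX\to\cY$ be the root stack of order $d+1$ along $\cD$, with reduced boundary $\cG$. Then $\omega_\cX=\cO(-\cG)$. The flag gives a chain $F=F_0\subset\dots\subset F_d=F(\cD)$, and hence a sheaf $\bF$ on $\cX$ with $\varrho_*\bF(j\cG)=F_j$ for $0\leq j\leq d$ \cite{BV}. The restriction $\bF|_\cG$ is a direct sum of skyscraper sheaves at the points $p_j$, one for each nontrivial character of $\mu_{d+1}$. Conversely, $\bF$ determines $F$ and the flag, also in families.

Put $\bI=[\cO\to\bF]$, and let $\pi$ be the projection to $M_n$. The traceless complex $\RcHom(\bI,\bI)_0$ has proper support, so
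$$\sR^+:=R\pi_*\RcHom(\bI,\bI)_0,\qquad \sR^-:=R\pi_*\RcHom(\bI,\bI(-\cG))_0$$
are perfect. The summands of $\bI|_\cG$ have distinct characters. We therefore have a triangle
\begin{equation}\label{eq triangle}
\sR^-\to\sR^+\to\sB:=\bigoplus_{j=1}^dR\pi_*\RcHom_D(\cO_{p_j},\cO_{p_j}),
\end{equation}
where $h^i(\sB)=\bigoplus_j\wedge^iT_{p_j}D$. Define
$$\sR:=\sR^+\times_{\sB}\tau^{\leq1}\sB,\qquad \bbT:=\sR[1],$$
using the homotopy fibre product. At a closed point, the obstruction space is
\begin{equation}\label{eq ob}
H^1(\bbT)=\mathrm{image}\big(H^2(\sR^-)\to H^2(\sR^+)\big).
\end{equation}
Replacing $\RcHom(\bI,\bI)_0$ by $\RcHom(\bF,\bF)$ defines $\sR_F^\pm$ and $\sR_F$ in the same way.

\begin{theorem}\label{thm obs}
The dual of $\bbT$ is a symmetric obstruction theory for $M_n\to B\times\cA$, of amplitude $[-2,0]$ and rank $2(n+d)$.
\end{theorem}

\begin{proof}
\emph{Step 1: Duality.} By relative duality \cite{RRV}, the trace pairing identifies $\sR^-$ with $(\sR^+)^\vee[-4]$. The first map in \eqref{eq triangle} is symmetric, so $\sB$ inherits a nondegenerate pairing with values in $\cO[-3]$. On $\tau^{\leq1}\sB$ this pairing is a map from a complex in degrees $\leq2$ to a sheaf in degree $3$. It has a null-homotopy, unique up to contractible choice, which identifies $\tau^{\geq2}\sB$ with $(\tau^{\leq1}\sB)^\vee[-3]$. Thus $\sR$ is an intersection of two Lagrangians in $\sB$, and has a nondegenerate symmetric pairing with values in $\cO[-4]$. On \eqref{eq ob}, the quadratic form is
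\begin{equation}\label{eq q}
q(\bar a)=\int\Omega\wedge\tr(a\circ\bar a),\qquad a\in H^2(\sR^-)\text{ with image }\bar a .
\end{equation}

\emph{Step 2: Deformations.} The complex $(\tau^{\leq1}\sB)[1]$ is the tangent complex of the smooth stack $\Lambda$ of $d$-tuples of length one sheaves on $D$. So $\bbT$ is the tangent complex of the following deformation problem: deform $\bI$ with fixed determinant, deform a point of $\Lambda$, and identify the two resulting complexes on $\cG$. The Atiyah class gives a morphism from $\bbT^\vee$ to the cotangent complex of $M_n\to B\times\cA$, inducing the tangent and obstruction maps of this problem \cite{Ill,BuF,HT}.

We check that its classical deformations are those of the flagged pair. Pairs are governed by the first term of the triangle
$$\RHom(\bI,\bF)\to\sR^+[1]\to\RHom(\bF,\cO)[2].$$
The last term lies in degrees $\geq1$, since $\bF$ has codimension three. So does the cone of $\bbT\to\sR^+[1]$. Both maps to $\sR^+[1]$ are therefore bijective on $H^{\leq0}$ and injective on $H^1$, and the three problems have the same deformations over Artinian rings. Purity gives $\Ext^{<0}(\bI,\bF)=0$. With Step 1, this gives the amplitude.

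\emph{Step 3: Rank.} The triangle $\bF[-1]\to\bI\to\cO$ gives a self-dual filtration of $\sR$ with graded pieces
\begin{equation}\label{eq pieces}
R\pi_*F[-1],\qquad \sR_F,\qquad (R\pi_*F)^\vee[-3].
\end{equation}
Here we use that $\bF|_\cG$ has no invariant part. By Riemann-Roch $\sR^-_F$ has rank zero, and $\tau^{\leq1}\sB$ has rank $-2d$.
\end{proof}

\begin{remark}\label{rmk filt}
In parabolic terms, $\sR^+$ is the complex of traceless endomorphisms of $I=[\cO\to F]$ whose restriction to $\cD$ preserves the filtration $G_1[-1]\to\dots\to G_d[-1]\to I|_\cD$. For $\sR^-$, the restriction strictly lowers the filtration. The pairing is the trace of the composition. So nothing changes if we use a root stack of higher order and any increasing sequence of nontrivial characters.
\end{remark}

The following is proved in Appendix \ref{app iso}.

\begin{prop}\label{prop iso}
The quadratic form $q$ vanishes at every point of the intrinsic normal cone of $M_n\to B\times\cA$.
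\end{prop}

\section{Orientations on moduli stacks}

Determinants are graded, as in \cite{KM}. An acyclic complex has a tautological trivialization of its determinant. Let $T\to B\times\cA$ be a reduced space. Let $F,G$ be flat families over $T$ of compactly supported pure one dimensional sheaves, normal to $\cD$ and to the singular divisors. Put
$$\lambda(F,G):=\det R\pi_*\RcHom(F,G).$$

Suppose that $C(F,G)$ is a perfect complex on $T$ formed functorially from the germs of $F$ and $G$ along $\cD$, possibly with flags, and that it is a sum of contributions from their common points on $\cD$. In a chart \eqref{eq chart}, translate $G$ by a small vector $v\in\C^3$. Over each point of $T$, the complex becomes acyclic for all but finitely many $v$. By Hartogs' theorem, the tautological trivialization of its determinant extends over all $v$. We call its value at $v=0$ the \emph{translation trivialization} $t(C)$. Composing the translations of two charts shows that it is independent of the chart. By uniqueness of the extension, it respects functorial triangles and dualities.

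The following is proved in Appendix \ref{app det}.

\begin{prop}\label{prop det}
There are trivializations $\tau(F,G)$ of $\lambda(F,G)$ with the following properties.
\begin{enumerate}
\item They are compatible with base change and direct sums, depend only on a neighbourhood of the supports, and are tautological when the supports are disjoint.
\item Under Serre duality, $\tau(F,G)$ is dual to $\tau(G,F\otimes\omega_\cY)$.
\item The ratio $\tau(F,G)/\tau(F,G(-\cD))$ is the translation trivialization of $\lambda(F,G|_\cD)$.
\end{enumerate}
\end{prop}

Recall that an orientation is a trivialization of $\det\bbT$ whose square is the trivialization given by duality, normalized as in \cite{OT1}. It is a section of a double cover, so we may work on the reduced stack.

\begin{theorem}\label{thm ori}
The stacks $M_n$ have canonical orientations. These are compatible with base change, depend only on a neighbourhood of the support, and are multiplicative for disjoint unions of pairs.
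\end{theorem}

\begin{proof}
Push-forward along $\varrho$ and its transpose give a self-dual sequence
$$R\pi_*\RcHom(F,F(-\cD))\to\sR_F^-\to\sR_F^+\to R\pi_*\RcHom(F,F),$$
whose composition is the natural map. Let $C_1$, $C_2=\sB$ and $C_3$ be the three cones. The sequence is defined for any two flagged sheaves, and its cones are local along $\cD$. So they have translation trivializations. Put
$$\tau^-:=\tau(F,F(-\cD))\otimes t(C_1),\qquad \tau^+:=\tau(F,F)\otimes t(C_3)^{-1}.$$
These trivialize $\det\sR_F^-$ and $\det\sR^+_F$. They are dual by Proposition \ref{prop det}(2), and their ratio is $t(\sB)$ by Proposition \ref{prop det}(3).

The residue of $\Omega$ gives a trivialization $\mathrm{vol}$ of $\det\tau^{\leq1}\sB=\bigotimes_j\omega_D|_{p_j}$. Then $o_F:=\tau^-\otimes\mathrm{vol}$ trivializes $\det\sR_F$. The dual trivialization is formed from $\tau^+$ and the dual of $\mathrm{vol}$. Hence the square of $o_F$ is a product of $d$ numbers. The $j$-th one compares two trivializations of $\det\RHom_D(\cO_{p_j},\cO_{p_j})$, given by translation and by the volume form. All germs of 3-folds with a volume form are isomorphic, so $o_F^2=c^d$ for a universal constant $c\neq0$.

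The outer terms of \eqref{eq pieces} are dual to each other, so $\det\sR\cong\det\sR_F$. As in \cite[\S4.1]{CZZ}, this isomorphism respects duality up to a factor $(c')^n$ with $c'$ universal. Fix square roots of these two constants once and for all, absorbing the normalization of \cite{OT1}, and rescale $o_F$. The result is an orientation. Its properties follow from Proposition \ref{prop det}(1).
\end{proof}

\section{Relative invariants}

\subsection{Virtual classes}\label{sec vir}
We need a definition which requires neither separatedness nor global resolutions. We use the six operations for sheaves on topological stacks; see \cite{HM}.

Let $M$ be a Deligne-Mumford stack over a smooth Artin stack of dimension $b$. Suppose it has an oriented symmetric obstruction theory $\bbT^\vee$ of rank $2v$, and that $q$ vanishes at all points of the intrinsic normal cone $\fC\subset\fE:=h^1/h^0(\bbT)$. Let
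$$\varpi:\fE^+:=\{\mathrm{Re}\,q\geq0\}\to M .$$

\begin{lemma}
The orientation determines an isomorphism $\varpi_!\Q\cong\Q[2v]$.
\end{lemma}

\begin{proof}
At a point of $M$, put $h^i=\dim H^i(\bbT)$. The fibre of $\varpi$ is the product of $B\C^{h^0}$ with
$$\{x+\sqrt{-1}\,y\in\C^{h^1}:|x|\geq|y|\}.$$
The map to $x$ is proper and its fibres are balls. So the stalk of $\varpi_!\Q$ is $\Q[2h^0-h^1]=\Q[2v]$.

Locally $\bbT$ has a self-dual model $[E_0\to E\to E_0^\vee]$. Let $E_{\mathbb R}\subset E$ be a positive definite real form. The pullback of its Thom class under $\mathrm{Re}:E\to E_{\mathbb R}$ generates every stalk. Hence $\varpi_!\Q[-2v]$ is the orientation local system of $E_{\mathbb R}$, which an orientation of $\bbT$ trivializes \cite{OT1}.
\end{proof}

Consequently $H^{\BM}_{2b}(\fE^+)\cong H^{\BM}_{2b+2v}(M)$. We define $[M]^{\vir}$ to be the image of $[\fC]$. With a global self-dual model, this is the intersection of the cone with $\sqrt{-1}\,E_{\mathbb R}$, as in \cite{OT2}.

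The isomorphism of the lemma commutes with base change and products. So the standard identities for the classes of cones \cite{BF,Man} give the following properties.
\begin{itemize}
\item[(V1)] The class is compatible with open restriction, with products, and with Gysin restriction to submanifolds of the base.
\item[(V2)] It is compatible with push-forward under a proper birational change of the smooth base.
\item[(V3)] Suppose $\fC$ lies in a closed vector bundle substack $\mathfrak N\subset\fE$ whose fibres give maximal isotropic subspaces of $H^1(\bbT)$. Then $[M]^{\vir}=\pm\,0^!_{\mathfrak N}[\fC]$, with a locally constant sign.
\end{itemize}
For (V3), note that a maximal isotropic subspace maps isomorphically to the real form. So restriction from $\fE^+$ to $\mathfrak N$ is an isomorphism on $\varpi_!\Q$.

\begin{definition}
For a log CY family, $[M_n]^{\vir}$ is defined by Theorems \ref{thm obs}, \ref{thm ori} and Proposition \ref{prop iso}. The class $[P_n]^{\vir}$ is its push-forward divided by $d!$.
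\end{definition}

For projective families, (V1) and Lemma \ref{lem proper} give deformation invariance. In particular, rescaling $\Omega$ does not change the class.

\subsection{Smooth curves and disjoint unions}

\begin{prop}\label{prop smooth}
Consider the open substack of $M_{1-g}$ where there are no bubbles and $F=\cO_C$, with $C$ smooth, connected and transverse to $D$. On it, $[M_{1-g}]^{\vir}$ is $\epsilon_{g,d}$ times the class of the perfect obstruction theory $(R\pi_*N_C)^\vee$. The sign $\epsilon_{g,d}$ depends only on $g$ and $d$.
\end{prop}

\begin{proof}
Here a flag is an ordering of $C\cap D$. The complex $\bbT$ is the push-forward of a complex of sheaves whose lowest cohomology is the sheaf $N_C$ of first order deformations. This gives $R\pi_*N_C\to\bbT$, bijective on $H^0$ and injective on $H^1$. The subspace $H^1(N_C)$ contains all obstructions, since deformations are locally unobstructed. It is isotropic, since coherent sheaves on a curve have no $H^2$. It has half the dimension of $H^1(\bbT)$, since $\chi(N_C)=d+1-g$. So (V3) applies.

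The sign is locally constant in every log CY family. Deformation to the normal cone of $C$, with parameter $t$ and volume form $t^{-3}\Omega$, is such a family. So we may assume that $Y$ is the total space of a rank three bundle $N$ on $C$, with an isomorphism $\det N\cong\omega_C(p_1+\dots+p_d)$. The moduli of these data is connected.
\end{proof}

Let $\rho$ be a partition of the set $\{1,\dots,d\}$. Let $Y^\rho$ be the disjoint union of copies of $Y$, one for each block $I\in\rho$. Let $M_{n,\rho}\subset M_n(Y^\rho/D^\rho)$ be the open and closed substack where each $p_j$ lies in the copy indexed by the block containing $j$.

\begin{prop}\label{prop product}
Let $Y$ be projective. The push-forward of $[M_{n,\rho}]^{\vir}$ to $\prod_{I\in\rho}Z_{\beta_I}$, where $D\cdot\beta_I=|I|$, is
$$\sum_{\sum n_I=n}\ \prod_{I\in\rho}\cyc_*[M_{n_I}(Y/D,\beta_I)]^{\vir}.$$
\end{prop}

\begin{proof}
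Let $\cA'$ parametrize an expansion with, for each $I$, a contraction $c_I$ of some of its bubbles, such that no bubble is contracted by every $c_I$. It is \'etale over $\cA$. In toric charts, the map $\cA'\to\cA^\rho$ is the subdivision which orders the heights of all the bubbles. So it is proper and birational.

In each copy of $Y$, contract the bubbles on which the pair is pulled back from $D$. This identifies $M_{n,\rho}$ with the base change of $\coprod\prod_IM_{n_I}$ to $\cA'$. Since $Rc_{I*}\cO=\cO$, Remark \ref{rmk filt} identifies the symmetric obstruction theories.

It remains to see that $c_I^*$ preserves the orientation of a pair. For a fixed pair, the expansions which contract to the given one vary in families in which $c_I$ is generically an isomorphism. The claim follows by continuity. Now apply (V1) and (V2).
\end{proof}

\section{Applications to Fano 4-folds}

\subsection{Connected classes}\label{sec conn}
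Consider a log CY family and an open subset $\cZ$ of its cycle space. Assume that the cycles in $\cZ$ have $D$-degree $d$, and that all their irreducible components have positive $D$-degree. Restrict all moduli stacks to $\cZ$, using the sum of the cycles for $Y^\rho$. Put
\begin{equation}\label{eq F}
\sF_n(\cZ):=\frac1{d!}\sum_\rho\mu_\rho\,\cyc_*[M_{n,\rho}]^{\vir},\qquad \mu_\rho:=(-1)^{|\rho|-1}(|\rho|-1)!.
\end{equation}
If $Y$ is Fano, Proposition \ref{prop product} and the expansion of the logarithm give $\sF_n(Z_\beta)=\sF_{n,\beta}$.

Let $\cZ^c\subset\cZ$ be the closed analytic subset of cycles with connected support. Let $\cZ^{(n)}$ be the union of the images of the $M_{n,\rho}$, which is also closed.

\begin{lemma}\label{lem conn}
The class $\sF_n(\cZ)$ is pushed forward from $\cZ^c\cap\cZ^{(n)}$.
\end{lemma}

\begin{proof}
Let $x\in M_{n,\rho}$. Each connected component of its cycle in $Y^\rho$ has positive $D$-degree, so contains some $p_j$. Thus $x$ splits into pieces indexed by a partition $\sigma(x)$ refining $\rho$. Let $\Gamma(x)$ be the graph on these pieces, in which two are joined if their cycles meet in $Y$.

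Identify points of $M_{n,\rho}$ and $M_{n,\rho'}$ which have the same pieces. The identified locus is the open substack of $M_{n,\rho\wedge\rho'}$ where any two parts lying in one block of $\rho$, or of $\rho'$, have disjoint cycles. It is open in both stacks. We obtain a non-separated Deligne-Mumford stack $\widehat M$, covered by the $M_{n,\rho}$, with a map $p:\widehat M\to\cZ^{(n)}$. A point $x$ lies in $M_{n,\rho}$ exactly when $\rho$ groups the vertices of $\Gamma(x)$ into independent sets.

The obstruction theory and orientation are constructed from the germ of the target along the support of the pair, and these germs glue. So \S\ref{sec vir} gives a class $[\widehat M]^{\vir}$ which restricts to each $[M_{n,\rho}]^{\vir}$. Regard it as a morphism from $p_!\Q$ to a shift of the dualizing complex of $\cZ^{(n)}$. Let $p_\rho$ be the restriction of $p$ to $M_{n,\rho}$, which is proper. Then $d!\,\sF_n$ is the composition of this morphism with
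$$\kappa:=\sum_\rho\mu_\rho\,\big(\Q\to p_{\rho!}\Q\to p_!\Q\big).$$

On a fibre of $p$, both $\sigma(x)$ and $\Gamma(x)$ are locally constant, because a cycle has finitely many decompositions. So the fibre is compact and separated, and each $M_{n,\rho}$ meets it in an open and closed subset. Therefore $p_!\Q$ lies in degrees $\geq0$, and $\kappa$ is determined by its stalks. These are the functions
$$x\longmapsto\sum_{\rho\,:\,x\in M_{n,\rho}}\mu_\rho .$$
The chromatic polynomial of $\Gamma(x)$ is $\sum N(N-1)\cdots(N-|\rho|+1)$, summed over the same $\rho$, and our function is its linear coefficient. If $p(x)\notin\cZ^c$, the graph is disconnected and the polynomial is divisible by $N^2$. So $\kappa$ vanishes off $\cZ^c$. The localization sequence finishes the proof.
\end{proof}

\subsection{Generic deformations}
From now on $Y$ is Fano and $\beta>0$. A map from a compact smooth, possibly disconnected, curve is \emph{simple} if it is generically injective. Components mapping into $D$ are called \emph{inner}, and are deformed as maps to $D$. The others are \emph{outer}. Let $\mathbb D$ be a disc.

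\begin{prop}\label{prop generic}
There exist a log CY family $\widetilde Y\to B\times\mathbb D$, an open set $\cZ$ of its cycle space as in \S\ref{sec conn}, and $t\in\mathbb D$, with the following properties.
\begin{enumerate}
\item[(a)] Over $0\in\mathbb D$, the family is open in $Y\times B$, and $\cZ_0$ is open in $Z_\beta\times B$.
\item[(b)] Suppose a class in $H^{\BM}_*(\cZ)$ has Gysin restriction $x\times[B]$ on $\cZ_0$, with $x\in H_*(Z_\beta)$, and has Gysin restriction zero on $\cZ_t$. Then $x=0$.
\item[(c)] Over $B\times\{t\}$, the simple maps onto supports of cycles in $\cZ_t$ are cut out transversally, when the point of $B$ is allowed to vary. So are the loci where, for a given order, specified outer components each meet an inner component or an earlier outer one. If all components are outer, so are the loci with prescribed multiple points, critical points, and tangencies between branches or with $D$.
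\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: A Stein set.} Embed $Z_\beta$ in a projective space $\bbP$. Let $p:B\to\bbP$ be a bundle of affine spaces whose total space is affine, and let $e:Z_\beta\to B$ be a continuous section. Choose an ample divisor $E=\{h=0\}$ in $Y$ which contains no component of any cycle in $Z_\beta$. A general hypersurface of high degree has this property. Writing $|z|$ for the support of $z$, the variety
$$\{(y,b)\in Y\times B:\ p(b)\in Z_\beta,\ y\in E\cap|p(b)|\}$$
is finite over $B$, hence affine. By Siu's theorem \cite{Siu}, it has a Stein open neighbourhood $W\subset Y\times B$.

The set $\{(y,e(z)):y\in|z|\}$ is compact. Fix a Hermitian metric on $\cO(E)$. For small $\varepsilon$, this set has a neighbourhood $U$ such that $U\cap\{|h|\leq3\varepsilon\}$ is relatively compact in $W$. Put
$$U_1=U\cap\{|h|<2\varepsilon\},\qquad U_2=U\cap\{|h|>\varepsilon\}.$$

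\emph{Step 2: Regluing.} For $m\geq0$ and $\eta\in\Gamma(W,\Omega_Y^2(\log D)(mE))$, define a vertical vector field $\xi$ on $W\setminus E$ by $\iota_\xi\Omega=d\eta$. Its flow preserves $D$ and $\Omega$. For each $m$ take a countable dense set of these fields, and rescale them to have norm at most one near the closure of $U_1\cap U_2$. List them as $\xi_1,\xi_2,\dots$, each occurring infinitely often. For small $v\in\ell^1$, reglue $U_2$ to $U_1$ by
$$\varphi_v=\lim_{j\to\infty}\exp(v_j\xi_j)\circ\dots\circ\exp(v_1\xi_1).$$
After a shrinking independent of $v$, this gives log CY families over $B$ which depend holomorphically on $v$; see \cite[\S5]{Par} and \cite[\S2.2]{KT} for regluing. In the chart $U_1$, the derivative with respect to $v_j$ is the transform of $\xi_j$ by the factors of index greater than $j$. Their composition tends to the identity. So at every $v$, the closed span of the derivatives contains all the fields $\xi$.

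\emph{Step 3: Transversality.} Let $f$ be a simple map from $C$ to a reglued fibre, such that every component meets $E\cap U_1$. Let $\mathcal T$ be $f^*T_D$ on inner components and $f^*T_{\widetilde Y}$ on outer components. We claim that for every effective divisor $\Sigma\subset C$, the cocycles $f^*\xi$ span $H^1(C,\mathcal T(-\Sigma))$.

Work at a point $y\in f(C)\cap E$. Take $\eta=g\eta'$, where $g$ vanishes on $f(C)$ and $\eta'$ is a logarithmic form with poles along $E$. Along $C$ we have $d\eta=dg\wedge\eta'$. At the generic point of a branch, these forms give all of $\mathcal T$. Indeed, three independent covectors generate all 3-forms on a 4-fold. For an inner branch take residues, and use that two independent covectors generate all 2-forms on a 3-fold.

The resulting germs $f^*\xi$ span a module over $\cO_{f(C),y}[h^{-1}]$. This ring is the product of the fields of meromorphic germs on the branches, because $f$ is simple. So every meromorphic germ of $\mathcal T$ along $f^{-1}(y)$ occurs. Since $W$ is Stein, we can prescribe finite jets of $\eta$ at finitely many points. We thus realize arbitrary principal parts along $f^{-1}(E)$, with the required vanishing on $\Sigma$. These principal parts span $H^1(C,\mathcal T(-\Sigma))$, which proves the claim.

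By the claim, the universal spaces of such maps, with $b$ and $v$ varying, are Banach manifolds, Fredholm over $\ell^1$. Evaluation of jets at distinct points is a submersion. The conditions in (c) are therefore transverse on the universal spaces. For the incidence conditions, move the outer components one at a time in the given order. There are countably many types, so the Sard-Smale theorem gives a residual set of $v$ for which they are all transverse. Choose $v$ such that $v/k$ lies in this set for all $k\geq1$. Let $\widetilde Y\to B\times\mathbb D$ be the family given by $t\mapsto\varphi_{tv}$.

\emph{Step 4: Recovering classes on $Z_\beta$.} The graph $\Gamma$ of $e$ is a compact subset of the cycle space over $t=0$. Let $\cZ$ be a small neighbourhood of $\Gamma$. An irreducible component of a cycle in $\cZ$ is close to a nonzero subcycle of a cycle in $Z_\beta$. So it meets $E\cap U_1$ and has positive $D$-degree.

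After shrinking $\cZ$, extend $(z,b)\mapsto e(z)$ from $\cZ_0$ to a continuous map $\tilde e:\cZ\to B$. Also extend each member $\alpha$ of a basis of $H^*(Z_\beta)$ from $\cZ_0$ to $\cZ$. Let $\theta$ be the pullback of the Thom class of the diagonal under $(\tilde e,b):\cZ\to B\times B$. Its support $\{\tilde e=b\}$ meets $\cZ_0$ in $\Gamma$. After shrinking $\cZ$ and $\mathbb D$ again, this support is proper over $\mathbb D$.

The pairing of $\alpha\cup\theta$ with the restriction to $\cZ_t$ of a Borel-Moore class is then independent of $t$. Its value on $x\times[B]$ is $\int_x\alpha$. This proves (b) for all $t\in\mathbb D$, and (c) holds for $t=1/k$ with $k$ large.
\end{proof}

Put $b=\dim B$. We use three open subsets of $\cZ_t^c$, all consisting of reduced cycles without inner components:
\begin{itemize}
\item $\cR$, the smooth rational curves transverse to $D$;
\item $\cE$, the smooth curves of genus one transverse to $D$;
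\item $\cU$, the curves of arithmetic genus zero which are smooth or have a single node.
\end{itemize}
Their complements are analytic. The sets $\cR$ and $\cE$ are also open in $\cZ_t$.

\begin{lemma}\label{lem dim}
We have $\dim\cZ_t^c\leq b+d+1$ and $\dim(\cZ_t^c\setminus\cR)\leq b+d$. If $\beta$ is not twice the class of a curve of anti-canonical degree one, then $\dim(\cZ_t^c\setminus(\cU\cup\cE))<b+d$.
\end{lemma}

\begin{proof}
Normalize the support of a cycle. Suppose it has $a$ outer components, of total genus $g$ and total $D$-degree $d'$, counted without multiplicities. An outer component of genus $g_i$ and degree $d_i$ has expected dimension $d_i+1-g_i$. An inner component has expected dimension zero, since $D$ is a Calabi-Yau 3-fold. Each incidence in Proposition \ref{prop generic}(c) has codimension two.

If there is an inner component, then $d'<d$, and connectedness gives $a$ incidences. The dimension is at most $b+d'-a-g<b+d$. Otherwise there are $a-1$ incidences, and the dimension is at most
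$$b+d'+2-a-g .$$
This equals $b+d+1$ only for reduced irreducible rational curves. It equals $b+d$ in three cases: a reduced irreducible curve of genus one, two reduced rational components, or one rational component with $d'=d-1$. In the last case $d'$ divides $d$, so the cycle is twice a curve of degree one. For small $\cZ$ this occurs only for the excluded $\beta$.

Finally, a further double point, a critical point or a tangency between branches lowers the dimension by at least two. A tangency with $D$ lowers it by one.
\end{proof}

\subsection{Contracted curves of genus one}

\begin{lemma}\label{lem genus one}
On $\cU$ we have $\cyc_*[\Mbar_{1,0}]^{\vir}=-\frac1{24}\cyc_*(\Theta\cap[\Mbar_{0,1}]^{\vir})$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop generic}(c), $\cU$ is identified with an open subset of $\Mbar_{0,0}$ which is smooth over the stack of prestable curves. Let $\pi:\mathcal C\to\cU$ be its universal curve, so that $\psi=c_1(\omega_\pi)$. Let $\delta\subset\cU$ be the nodal divisor.

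A genus one map over $\cU$ contracts a subcurve of genus one. It lies in $N_1=\mathcal C\times\Mbar_{1,1}$, or in the $\Mbar_{1,2}$-bundle $N_2\to\delta$ where the subcurve is inserted at the node. Relative to the stack of prestable curves, the obstruction bundle is
$$V=\mathbb E^\vee\otimes\ev^*T,$$
where $\mathbb E$ is the Hodge line bundle, $T$ is the vertical tangent bundle, and we evaluate at the contracted curve.

The Kuranishi section is computed as in \cite{HL}. Multiply local coordinates on the target by a generator $\omega$ of $\mathbb E$, and integrate over circles on the branches adjacent to the contracted curve. Let $a$ be the smoothing parameter defining $N_1$, and $b_1,b_2$ those defining $N_2$. On the $i$-th branch, $\omega$ is $ab_i$ times a form whose limit has a double pole without residue. So the section is $ab_1w_1+ab_2w_2$, where $w_i$ specializes to a nonzero tangent vector to that branch. Away from $N_1$ the factor $a$ is a unit, and away from $N_2$ the section is $aw$ with $w\neq0$.

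The vectors $w_1,w_2$ are independent. Hence the zero scheme is the divisor $N_1$ together with the residual scheme $N_2$ of codimension two. The equations are pulled back from the stack of prestable curves, so the residual intersection formula \cite[\S9.2]{Fu} applies globally:
$$[\Mbar_{1,0}]^{\vir}=c_3\big(V-\cO(N_1)\big)\cap[N_1]+c_2\big(V(-N_1)-N_{N_2}\big)\cap[N_2].$$

Put $\lambda=c_1(\mathbb E)$. On $N_1$ we have $\cO(N_1)=\mathbb E^\vee\otimes\omega_\pi^\vee$, and $\int_{\Mbar_{1,1}}\lambda=1/24$. So the first term pushes forward to
$$-\tfrac1{24}\,\pi_*\big(c_2(T)+c_1(T)\psi+\psi^2\big).$$
On a fibre of $N_2\to\delta$ we have $\psi_1=\psi_2=\lambda+[N_1]$. There $c(V(-N_1)-N_{N_2})=(1-\psi_1)^2$, and $\int_{\Mbar_{1,2}}\psi_1^2=1/24$. So the second term pushes forward to $[\delta]/24$. Finally, $\pi_*\psi^2=-[\delta]$ by Grothendieck-Riemann-Roch.
\end{proof}

\subsection{The correspondence}

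\begin{theorem}\label{thm main}
The three identities of Theorem \ref{intro B} hold in $H_*(Z_\beta)$.
\end{theorem}

\begin{proof}
Both sides of each identity are defined on $\cZ$ and commute with restriction to $\cZ_0$ and $\cZ_t$. By Proposition \ref{prop generic}(a) and (b), it suffices to prove the identities on $\cZ_t$.

First consider a relative pair whose cycle is a reduced curve $C$ with no component in $D$. On a bubble, $F$ is supported on fibres $\bbP^1$. It pushes forward to a vector bundle $V$ on $\bbP^1$ which is generically generated by global sections. So $\deg V\geq0$. Equality would mean that the pair is pulled back from $D$ on this bubble, which stability forbids. Hence
\begin{equation}\label{eq chi}
\chi(F)=\chi(F|_Y)+\sum_{\mathrm{bubbles}}\deg V\geq\chi(\cO_C),
\end{equation}
with equality only if there are no bubbles and $F=\cO_C$.

Over $\cR$ and $\cE$ the cycle is indecomposable, so only the partition with one block contributes to \eqref{eq F}. By \eqref{eq chi}, the maps $M_1|_\cR\to\cR$ and $M_0|_\cE\to\cE$ are coverings of degree $d!$. Propositions \ref{prop smooth} and \ref{prop generic}(c) give
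\begin{equation}\label{eq generic}
\sF_1(\cZ_t)|_\cR=\epsilon_{0,d}[\cR],\qquad \sF_0(\cZ_t)|_\cE=\epsilon_{1,d}[\cE].
\end{equation}

(1) By Lemma \ref{lem conn}, $\sF_n(\cZ_t)$ comes from $H^{\BM}_{2(b+d+n)}(\cZ^c_t)$. This group vanishes for $n\geq2$ by Lemma \ref{lem dim}.

(2) Both sides come from $H^{\BM}_{2(b+d+1)}(\cZ_t^c)$, which injects into $H^{\BM}_{2(b+d+1)}(\cR)$ by Lemma \ref{lem dim}. The Gromov-Witten class restricts to $[\cR]$, so the identity follows from \eqref{e\-q generic}.

(3) Let a cycle in $\cU$ be distributed among the copies of $Y$. By \eqref{eq chi}, a pair with this cycle has Euler characteristic at least one. So $\cZ_t^{(0)}$ does not meet $\cU$, and by Lemma \ref{lem conn} the left side comes from $\cZ^c_t\setminus\cU$. By Lemma \ref{lem genus one}, so does the right side. By Lemma \ref{lem dim}, the group $H^{\BM}_{2(b+d)}(\cZ^c_t\setminus\cU)$ injects into $H^{\BM}_{2(b+d)}(\cE)$. Over $\cE$ there are no maps of genus zero, and the genus one class is $[\cE]$. The identity follows from \eqref{eq generic}.
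\end{proof}

\appendix

\section{Proof of Proposition \ref{prop det}}\label{app det}

Two curves in a 4-fold are expected to meet only in codimension two. So Hartogs' theorem would trivialize $\lambda(F,G)$ if the curves could be moved. Since they may be rigid, we move the equations of the diagonal instead.

Let $X$ be a space over a reduced space $T$, and let $\Delta\subset X$ be locally cut out by a regular sequence $e=(e_1,\dots,e_4)$. Let $S\subset X$ be closed and locally projective over $T$. Assume that the fibres of $S$ have dimension $\leq2$ and those of $S\cap\Delta$ have dimension $\leq1$. The commutative dg algebra
$$\cK:=\cO_\Delta\otimes^L\cO_S$$
is locally the Koszul complex $K(e)$. For a $T$-flat coherent sheaf $H$ and a perfect complex $C$ on $S$, put $\lambda_H(C)=\det R\pi_*(C\otimes H)$. We construct a trivialization $\tau_H$ of $\lambda_H(\cK)$, and then apply this to the diagonal.

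\emph{Step 1: Trivializing by deformation.} Suppose $C\otimes H$ has finite support over $T$. Suppose also that, near each point of this support, $C$ is the pullback under a map $u$ to $\C^N$ of a complex which is exact outside codimension four. Replace $u$ by $u+v$, for small $v\in\C^N$. Since the fibres of $S$ have dimension $\leq2$, the push-forward is acyclic outside fibrewise codimension two in $T\times\C^N$. The tautological trivialization extends by Hartogs' theorem. Its value at $v=0$ is the \emph{local trivialization} of $\lambda_H(C)$.

We may add these translations to any holomorphic deformation of $u$. Hence every generically acyclic deformation of $u$ computes the local trivialization. It follows that local trivializations respect each isomorphism, triangle or duality which extends to such a deformation.

Similarly, let $K(s)$ be the Koszul complex of at least four sections of globally generated line bundles on $S$. Deforming the sections gives a \emph{global trivialization} of $\lambda_H(K(s))$, compatible with duality. When the support is finite it equals the local one, since a global deformation is also a local deformation.

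\emph{Step 2: Definition of $\tau_H$.} Work locally on $T$. Let $\mathcal I$ be the homotopy fibre of $\cO_S\to\cK$. Choose sufficiently ample line bundles $A_1,\dots,A_4$ and sections $s_i$ of $\mathcal I\otimes A_i$. Each $s_i$ is a section of $A_i$ with a null-homotopy in $\cK\otimes A_i$. So we obtain a map of dg algebras
$$\alpha:K(s)\to\cK .$$
Near a point of $\Delta$ we have $s=Me$ for a $4\times4$ matrix $M$, and $\alpha$ is given by the exterior powers of $M$. Its cone is exact off $\{Me=0,\ \det M=0\}$, which has codimension four in the space of pairs $(M,e)$. Away from $\Delta$ the cone is $K(s)[1]$.

Call $s$ \emph{good} if the cone has finite support over $T$. Then Step 1 trivializes its determinant. Other local choices of $e$ and $M$ differ by an invertible matrix and a homotopy. These extend to deformations, so give the same result. Let $\tau_H$ be the product of this trivialization with the global trivialization of $\lambda_H(K(s))$.

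\emph{Step 3: Independence of choices.} Fix a point of $T$, and let $s$ range over a large finite dimensional space. If $s$ is not good, then it vanishes somewhere off $\Delta$, or $\det M$ vanishes on a whole curve in $S\cap\Delta$. Each condition has codimension at least two. So $\tau_H$ extends holomorphically over all $s$. It is invariant under rescaling $s$, and is therefore constant.

To change the line bundles, replace $s_1$ by $as_1$, where $a$ is a general section of a very ample bundle. Write $s'=(s_2,s_3,s_4)$. The cone of $K(as_1,s')\to K(s_1,s')$ is a twist of $K(a,s')[1]$, which has finite support. This triangle extends to global deformations of $(a,s)$, and to local deformations of $(a,M,e)$. By Step 1, $\tau_H$ is unchanged.

Thus $\tau_H$ is globally defined. By construction it is natural, independent of $S$, compatible with base change, and multiplicative in short exact sequences of flat sheaves $H$. If $\Supp H\cap\Delta$ is finite over $T$, deforming $(M,e)$ shows that $\tau_H$ is the local trivialization of $\lambda_H(K(e))$.

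\emph{Step 4: Duality.} Suppose $H$ is fibrewise Cohen-Macaulay of dimension two, with Grothendieck dual sheaf $H^*$. Suppose also that $\det N_\Delta$ extends to a line bundle $\ell$ on $X$. Then $\cK^\vee=\cK\otimes\ell[-4]$, and $\lambda_H(\cK)$ is dual to $\lambda_{H^*\otimes\ell}(\cK)$. We claim that $\tau_H$ is dual to $\tau_{H^*\otimes\ell}$.

The dual of $\tau_H$ is computed from $\alpha^\vee$. Put $A=A_1\otimes\dots\otimes A_4$ and consider
$$K(s)\otimes\ell\xrightarrow{\ \alpha\ }\cK\otimes\ell\xrightarrow{\ \alpha^\vee\ }K(s)\otimes A .$$
We must show that the global trivializations of the two ends differ by the product of the local trivializations of the two cones.

The composition is $K(s)$-linear. By Serre vanishing, it is multiplication by a section $m$ of $A\otimes\ell^{-1}$ on $S$. So its cone is a twist of $K(s,m)$, with finite support. Deforming $(s,m)$ globally shows that the two ends differ by the local trivialization of this cone. Near a point of $\Delta$, the function $m$ is a unit times $\det M$, plus a combination of the $s_i$. So deformations of $(M,e)$ induce deformations of $(s,m)$, to which the whole diagram extends. Away from $\Delta$, simply deform $s$. Step 1 now proves the claim.

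\emph{Step 5: The diagonal.} Where both factors lie on the same singular divisor, $\cY\times_T\cY$ has local equations $xy=x'y'=u$, with $u$ a function on $T$. Let $X\to\cY\times_T\cY$ be the pullback to $T$ of the blow-ups of the ideals $(x,x')$ in the universal family. This modification is crepant and symmetric in the two factors. In the chart $x=ax'$, $y'=ay$, the diagonal lifts isomorphically. It is cut out by $a-1$ and the three coordinate differences on $\bbB$. So it is a regular embedding $\Delta\subset X$ of codimension four, with $\det N_\Delta=\omega_\cY^{-1}$.

By \eqref{eq chart} we have $F^\vee=F'[-3]$, where $F'$ is a sheaf which is finite and flat over $\cN$. Let $H$ be the pullback of $F'\boxtimes G$ to $X$, and let $S$ be its support. In the charts, $H$ is finite and flat over the modification of $\cN\times_T\cN$. So the pullback is also the derived pullback, and $H$ is $T$-flat with Cohen-Macaulay fibres of dimension two. The space $S$ is locally projective over $T$, since the supports of $F$ and $G$ are. Up to shift,
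$$R\pi_*(\cK\otimes H)=R\pi_*\RcHom(F,G).$$

Let $\tau(F,G)$ be the trivialization induced by $\tau_H$. Property (1) follows from Step 3. Property (2) follows from Step 4 and the symmetry of $X$. For (3), use the sequence $0\to G(-\cD)\to G\to G|_\cD\to0$. For its last term $\Supp H\cap\Delta$ is finite, so $\tau_H$ is the local trivialization. Translating $G$ along $\bbB$ is a generically acyclic deformation of $e$, so it computes this trivialization. \qed

\section{Proof of Proposition \ref{prop iso}}\label{app iso}

By curve selection in the blow-up of a local chart, every nonzero point $o\in H^1(\bbT)$ of the cone is a curvilinear obstruction; compare \cite[Prop.~4.7]{BF}. That is, there is an arc in $B\times\cA$ with parameter $s$, and a flagged pair over $\C[s]/s^m$, whose obstruction to lifting modulo $s^{m+1}$ is $o$. Put $R=\C[s]/s^{2m+1}$, and let $(X,G)$ be the pullback of $(\cX,\cG)$ to $R$. Let $\Sigma$ be the support of the pair.

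\emph{Step 1: The square of the obstruction.} Since $\Lambda$ is smooth, $\bI|_\cG$ extends over $R$. Glue this extension to $\bI$. We get a perfect complex $E$ on the closed substack $X'\subset X$ with ideal
$$J=s^m\cO_X(-G),$$
trivialized off $\Sigma$. Note that $J^3=0$. The truncated Atiyah class of $E$ is an element $\hat o\in\Ext^2_\Sigma(E,E\otimes J/J^2)$. Its reduction along $J/J^2\to J/sJ$ is the obstruction to lifting $\bI$ with its boundary value prescribed. This reduction is traceless, because $\Sigma$ has codimension three. So it is a class in $H^2(\sR^-)$, and it maps to $o$. By \eqref{eq q}, the image of $\tr(\hat o\circ\hat o)$ under
$$H^4_\Sigma(J^2)\to H^4_\Sigma(\cO_X(-G))\xrightarrow{\ \int\Omega\wedge\ }R$$
is $s^{2m}q(o)$. It suffices to show that its image in the middle group vanishes.

\emph{Step 2: The Chern character.} The class $2\,\mathrm{ch}_2(E)$ lies in the second step of the Hodge filtration of completed derived de Rham cohomology, and its leading term is the trace of the square of the Atiyah class \cite[\S2.3]{PTVV}. This holds for perfect complexes over any sheaf of $\C$-algebras, by pullback from the stack of perfect complexes. The trivialization of $E$ gives the class support in $\Sigma$.

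As $J$ is nilpotent, the completed derived de Rham complex of $X'$ maps to $\Omega^\bullet_{X/R}$, filtered by the subsheaves $J^{p-i}\Omega^i$; see \cite[Ch.~VIII]{Ill}. Hence $\tr(\hat o\circ\hat o)$ lifts to the fourth hypercohomology, with supports in $\Sigma$, of
$$J^2\to J\,\Omega^1_{X/R}\to\Omega^2_{X/R}\to\cdots .$$
This is a subcomplex of
$$L^\bullet:=\ker\big(\Omega^\bullet_{X/R}\to\Omega^{\leq1}_{G/R}\big),\qquad L^0=\cO_X(-G).$$
So it is enough to prove that $\mathbb H^4_\Sigma(L^\bullet)=0$.

\emph{Step 3: Vanishing.} Work in a chart \eqref{eq chart}, with projection $\mathrm{pr}$ to $\cN$. By the Poincar\'e lemma, $\Omega^\bullet_{X/R}$ is quasi-isomorphic to $\mathrm{pr}^{-1}\Omega^\bullet_{\cN/R}=\mathrm{pr}^!\,\Omega^\bullet_{\cN/R}[-6]$. The map $\Sigma\to\cN$ is finite, so its exceptional pullback is left exact. Thus the local cohomology of $\Omega^\bullet_{X/R}$ along $\Sigma$ lies in degrees $\geq6$, and $\mathbb H^4_\Sigma(\Omega^\bullet_{X/R})=0$.

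The set $\Sigma\cap G$ is finite, and $G$ is smooth of relative dimension three. Therefore
$$\mathbb H^3_\Sigma(\Omega^{\leq1}_{G/R})=\ker\big(d:H^3_\Sigma(\cO_G)\to H^3_\Sigma(\Omega^1_{G/R})\big).$$
This is zero, because a nonzero principal part has nonzero derivative. The long exact sequence gives $\mathbb H^4_\Sigma(L^\bullet)=0$. Hence $s^{2m}q(o)=0$ in $R$, and $q(o)=0$. \qed

\end{document}
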